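\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{thmone}{Theorem 1}
\newtheorem*{thmtwo}{Theorem 2}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\e}{\varepsilon}
\newcommand{\de}{\mathrm{d}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\numberwithin{equation}{section}

\begin{document}

\title[Sharp enstrophy growth for Navier--Stokes]{Localized waves on a vortex: sharp enstrophy growth for the Navier--Stokes equations}
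\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Numerical optimization by Kang, Yun and Protas indicates that a three-dimensional periodic Navier--Stokes flow with initial enstrophy $E$ can reach an enstrophy of order $E^{3/2}$. We prove that this happens for every large $E$. Our solutions stay at that level for a whole turnover time $E^{-1/2}$, and over such an interval no solution can do better, up to a constant factor. The solutions start next to a columnar vortex that violates Rayleigh's criterion. The vortex amplifies a localized wave of viscous wavelength, which we follow up to an amplitude independent of the viscosity. As for the localized Beltrami fields of Ciampa and Luc\`a, the self-interaction of the wave costs a derivative of its envelope and no power of its frequency.
\end{abstract}

\maketitle

\section{Introduction}
On the torus $\T^3=(\R/2\pi\Z)^3$ we study the initial value problem for the incompressible Navier--Stokes equations without external force,
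\begin{equation}\label{NS}\tag{NS}
\begin{cases}
\partial_t u+(u\cdot\nabla)u+\nabla P=\nu\Delta u,\\
\dive u=0,\\
u(0,\cdot)=u_0.
\end{cases}
\end{equation}
Here $u$ is the velocity, which we always take with zero mean, $P$ is the pressure and $\nu>0$ is the viscosity. The \emph{enstrophy} is
$$
\E(u):=\tfrac12\|\curl u\|_{L^2}^2=\tfrac12\|\nabla u\|_{L^2}^2 .
$$
A solution stays smooth as long as its enstrophy is bounded. The enstrophy also measures the loss of energy, since Leray--Hopf solutions satisfy
\begin{equation}\label{energy}
\tfrac12\|u(t)\|_{L^2}^2+2\nu\int_0^t\E(u(s))\,\de s\le \tfrac12\|u_0\|_{L^2}^2 .
\end{equation}
We ask how large the enstrophy can become, first for large data at fixed viscosity, and then for bounded data at small viscosity.

\subsection{Growth of the enstrophy}
Let $\nu=1$ and $E:=\E(u_0)$. The classical inequality $\frac{\de}{\de t}\E\le C\E^3$ gives no global bound when $E$ is large. Lu and Doering \cite{LD} asked how much enstrophy the equations can really produce, and they found numerically that the cubic rate is attained at a single instant. Ayala and Protas \cite{AP17} observed that the maximizers lose this rate at once and give little growth. Kang, Yun and Protas \cite{KYP} then maximized the enstrophy at a later time over all data with given $E$. In the range accessible to computation they found the law
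\begin{equation}\label{law}
\max_{u_0}\ \max_{t>0}\ \E(u(t))\approx C E^{3/2}.
\end{equation}
See \cite{Pr} for a recent account of this program. For the viscous Burgers equation the same law was found numerically in \cite{AP11} and proved by Albritton and De Nitti \cite{AD}.

For \eqref{NS}, as far as we know, neither inequality in \eqref{law} has been proved. The best lower bound known to us has exponent $4/3$. It comes from the elementary example of a planar shear flow that transports a vertical velocity, whose gradient grows linearly in time until diffusion takes over. Our first result shows that the growth in \eqref{law} does occur.

\begin{thmone}
Let $\nu=1$. There are constants $c,C,E_*>0$ such that the following holds for every $E\ge E_*$.
\begin{itemize}
\item There is a smooth divergence-free $u_0$ with $\E(u_0)=E$ whose solution is smooth on an interval $[0,T]$, with $E^{-1/2}\le T\le CE^{-1/2}\log E$, and satisfies
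$$
\E(u(t))\ge cE^{3/2}\qquad\text{for all } t\in[T-E^{-1/2},T].
$$
\item For every Leray--Hopf solution with $\E(u_0)=E$, the average of $\E(u(t))$ over any time interval of length $E^{-1/2}$ is at most $\frac12E^{3/2}$.
\end{itemize}
\end{thmone}

The second item follows at once from \eqref{energy}, so the content of the theorem is the first. Together they determine, up to a constant factor, the largest enstrophy that a flow can sustain for one turnover time $E^{-1/2}$.

\begin{rem}
We do not prove the upper bound in \eqref{law} at every instant. Such a bound would imply global regularity, and Theorem 1 does not exclude higher peaks of shorter duration. We also make no claim about smoothness after time $T$.
\end{rem}

\subsection{Dissipation near a vortex}
After rescaling, Theorem 1 says that data of bounded enstrophy can produce a dissipation rate $\nu\|\nabla u\|_{L^2}^2$ that stays away from zero as $\nu\to0$. This is the rate postulated in Kolmogorov's theory. It has been realized with forces that depend on $\nu$, see \cite{BD,BCCDS,CP}, and a boundary-driven setting is treated in \cite{Bdry}. Jeong and Yoneda \cite{JY} obtained a dissipation of order one without force, but the enstrophy of their data is already at least of order $\nu^{-1}$.

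Our data are very close to a fixed smooth flow. We identify $\T^3$ with $[-\pi,\pi)^3$ and use cylindrical coordinates $(r,\vartheta,z)$. A \emph{columnar vortex} is a smooth field $U=V(r)e_\vartheta$ supported in $\{r<\pi\}$. It is a steady solution of the Euler equations. Put
$$
\Omega:=V/r,\qquad W:=V'+V/r .
$$
We call $r_0\in(0,\pi)$ an \emph{unstable radius} if $V$ is real analytic near $r_0$ and
$$
\sigma_0^2:=-2\Omega(r_0)W(r_0)>0 .
$$
Since $2\Omega W=r^{-3}(r^2V^2)'$, the inequality means that Rayleigh's criterion \cite{Ray} fails at $r_0$. The criterion fails somewhere for every nonzero columnar vortex, so the only real restriction is analyticity near one such radius.

\begin{thmtwo}
Let $U$ be a columnar vortex with an unstable radius. There is $c>0$ with the following property. For every integer $q\ge1$ there is $C_q>0$ such that, for all sufficiently small $\nu$, there is a smooth divergence-free $u_0^\nu$ with
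$$
\|u_0^\nu-U\|_{C^q}\le\nu^q
$$
whose solution is smooth on an interval $[0,T_\nu]$, with $\sigma_0^{-1}\le T_\nu\le C_q\log(1/\nu)$, and satisfies
$$
\nu\|\nabla u^\nu(t)\|_{L^2}^2\ge c\qquad\text{for all } t\in[T_\nu-\sigma_0^{-1},T_\nu].
$$
\end{thmtwo}

\begin{rem}
The constant $c$ does not depend on $q$. Letting $q\to\infty$ slowly, we get data that converge to $U$ in $C^\infty$ and lose a fixed amount of energy. This is not anomalous dissipation on a fixed time interval, which cannot occur near a smooth steady flow. Proposition \ref{prop:time} shows that the logarithmic waiting time is necessary.
\end{rem}

Let us describe the proof. It shares two features with the work of Ciampa and Luc\`a \cite{CL}, who localize Beltrami fields and use, among others, the data $\curl(\phi B_N)$ with $B_N=(\sin Nz,\cos Nz,0)$. The first is that the nonlinear term of such a wave is small compared with its gradient, because it only involves derivatives of the envelope $\phi$. The second is that the datum is prepared by running the linear evolution backward from the target time. Our wave is also horizontal and oscillates in $z$, but it is linearly polarized and is placed inside the vortex. To leading order the solution is
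$$
U+\alpha\, e^{(\sigma(r)-\nu N^2)(t-T)}\phi(r-r_0)\cos(Nz)\Big(e_r+\frac{\sigma}{2\Omega}e_\vartheta\Big),\qquad \sigma:=\sqrt{-2\Omega W},
$$
where
\begin{enumerate}[$i)$]
\item $N$ is of order $\nu^{-1/2}$, but small enough that the amplification $\sigma$ beats the damping $\nu N^2$;
\item $T$ is a large multiple of $\log N$, so the wave is negligible at $t=0$;
\item $\alpha$ is small but independent of $\nu$, so that $\|\nabla u(T)\|_{L^2}\simeq N$;
\item $\phi$ has compact support, and is holomorphic in a rhombus over that support.
\end{enumerate}

The difficulty lies in $iii)$. The wave has a gradient of size $\alpha N$, and energy estimates lose a factor $e^{C\alpha N}$. An expansion of finite order therefore fails long before the amplitude reaches $\alpha$. The loss can be avoided by using analyticity. However, an analytic envelope cannot vanish in the region where the vortex is stable, and there the backward evolution would not make it small. This is the reason for $iv)$. We work with functions whose radius of analyticity is proportional to their local size. At the ends of the support, where this radius vanishes, viscous smoothing takes its place.

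Several ingredients have precedents. Short-wave centrifugal instability is classical \cite{Bay,LH,FV}, and so are exact plane waves on linear flows \cite{CC}. Oscillations of large amplitude are studied in \cite{CGM}. Nonlinear instability of inviscid vortex columns is proved in \cite{AO}, with a fixed wave number, whereas we need an amplitude uniform in $N$. We sum a series in the amplitude as Grenier and Nguyen do for boundary layers \cite{GN}, following \cite{Gr}, and we use norms of Nagumo type \cite{Wa}. Complex domains that shrink to the real axis appear in \cite{BGK,KVW}. To our understanding, short waves amplified by a swirling flow also enter the forced blow-up construction announced in \cite{OAI}. Nothing from that work is used here.

\subsection*{Organization of the paper}
Section 2 introduces the equations for the wave and the function spaces. In Section 3 we construct the wave. In Section 4 we transfer it to the torus and prove Theorems 1 and 2. Section 5 shows that the time scale in Theorem 2 is optimal. The Appendix contains a lemma on the heat flow.

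\section{Notations and preliminaries}
We fix a columnar vortex $U$ with an unstable radius $r_0$. If $u$ solves \eqref{NS} with viscosity $\nu$, then
\begin{equation}\label{scaling}
\beta u(\beta t,\cdot)\quad\text{solves \eqref{NS} with viscosity }\beta\nu,\qquad\beta>0.
\end{equation}
Hence we may and do assume $\sigma_0=1$. The parameters of the construction are
\begin{equation}\label{param}
K,N\in\N,\qquad \mu\in[\tfrac1{40},\tfrac1{10}],\qquad \nu=\mu N^{-2},\qquad T=K\log N,\qquad\gamma=\tfrac34 .
\end{equation}
The constants $c,C$ depend only on $U$ and $r_0$, while $C_K$ may also depend on $K$. We always take $N$ large in terms of $U$, $r_0$ and $K$. All estimates are uniform in $\mu$.

\subsection{The equations for the wave}
The heat flow of $U$ in the plane has the form $e^{s\Delta}U=V_s(r)e_\vartheta$. Let $\Omega_s,W_s$ be defined from $V_s$ as above. We regard these as functions of $x=r-r_0$ and write $\partial=\partial_x$. By Lemma \ref{lem:heat} we can fix $a>0$, with $[r_0-3a,r_0+3a]\subset(0,\pi)$, such that $\Omega_s$, $W_s$ and $\sigma=\sqrt{-2\Omega W}$ are holomorphic near the complex disc $|x|\le3a$ and satisfy there, for small $s$,
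\begin{equation}\label{coef}
|\sigma-1|\le0.01,\qquad \sup|2\Omega_s|\cdot\sup|W_s|\le1.01 .
\end{equation}
On this disc $\Omega_s$ and $W_s$ have Taylor expansions of every order at $s=0$, with holomorphic coefficients and uniform remainders.

Choose $\xi\in C_c^\infty((-3a,3a))$ with $0\le\xi\le1$ and $\xi=1$ on $[-2a,2a]$. Set $b:=\xi/(r_0+x)$ and $D:=\partial+b$. For triples $v=(f,g,h)$ and $\tilde v=(\tilde f,\tilde g,\tilde h)$ of functions of $(t,x,z)\in[0,T]\times\R\times\T$ we define
\begin{align*}
\G v&:=\partial_tv-\nu\partial_z^2v-\nu(\partial Df,\ \partial Dg,\ D\partial h),\\
\cC v&:=\xi\,(-2\Omega_{\nu t}\,g,\ W_{\nu t}\,f,\ 0),\\
\cN(v,\tilde v)&:=(f\partial+h\partial_z)\tilde v+b\,(-g\tilde g,\ f\tilde g,\ 0).
\end{align*}
With $\nabla p:=(\partial p,0,\partial_zp)$, consider the system
\begin{equation}\label{model}
\G v+\cC v+\cN(v,v)+\nabla p=0,\qquad Df+\partial_zh=0 .
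\end{equation}
For $|x|\le2a$ this is exactly the Navier--Stokes system for the axisymmetric field $fe_r+(V_{\nu t}+g)e_\vartheta+he_z$, with pressure $p+\int V_{\nu t}^2r^{-1}\de r$. We will solve it on the whole line.

A \emph{wave} is a triple of the form
$$
v=\sum_{n\ge0}\big(f_n\cos nNz,\ g_n\cos nNz,\ h_n\sin nNz\big),\qquad h_0=0,
$$
with coefficients that depend on $(t,x)$. It has \emph{degree} $k$ if the coefficients vanish for $n>k$. If $v,\tilde v$ are waves of degrees $i,j$, then $\cN(v,\tilde v)$ is a wave of degree $i+j$. Pressures are cosine series $p=p_0+p^*$, where $p^*$ collects the modes $n\ge1$.

\subsection{Functional spaces}
Fix $\kappa_0:=1/20$, $\Lambda:=3000$ and $\eta:=\Lambda/N$. For real $x$ let
$$
d(x):=\max\{a-|x|,0\},\qquad \ell:=d+\eta,\qquad
w(x):=\begin{cases}\ell(x)&|x|\le a,\\ \eta\, e^{-(|x|-a)/\eta}&|x|\ge a.\end{cases}
$$
For complex arguments, $d,\ell,w$ are evaluated at the real part. Note that
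\begin{equation}\label{weight}
d\le w\le\ell\le C,\qquad w(x')\le w(x)\,e^{|x-x'|/\eta}.
\end{equation}
For $0\le\kappa\le\kappa_0$ consider the open rhombus $R_\kappa:=\{\zeta\in\mathbb C:|\im\zeta|<\kappa\, d(\zeta)\}$, which is empty if $\kappa=0$, and put
$$
|F|_\kappa:=\sup_{\R\cup R_\kappa}\frac{|F|}{w},\qquad
\|F\|_{\kappa,\lambda}:=\sup_{0\le t\le T}e^{\lambda(T-t)}|F(t)|_\kappa .
$$
Let $X_\kappa$ be the Banach space of continuous functions on $\R$ that extend holomorphically from $(-a,a)$ to $R_\kappa$ and have $|F|_\kappa<\infty$. Let $X_{\kappa,\lambda}$ be the Banach space of continuous functions on $[0,T]\times\R$ with $F(t)\in X_\kappa$ and $\|F\|_{\kappa,\lambda}<\infty$. The norm of a Fourier series in $z$ is the sum of the norms of all its coefficients.

Let $\kappa<\kappa'\le\kappa_0$ and $\zeta\in(-a,a)\cup R_\kappa$. The disc with center $\zeta$ and radius $(\kappa'-\kappa)d(\zeta)/3$ lies in $R_{\kappa'}$, and $w\le2w(\zeta)$ on it. Cauchy's estimate then gives
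\begin{equation}\label{cauchy}
|d\,\partial F|_\kappa\le\frac{6}{\kappa'-\kappa}\,|F|_{\kappa'} .
\end{equation}
Since $w\le\ell$, we also have the product estimate
\begin{equation}\label{product}
|FG|_\kappa\le|F|_\kappa\,|\ell G|_\kappa .
\end{equation}

\subsection{Estimates for convolution operators}
Let $Q_m:=(m^2-\partial^2)^{-1}$. It matters below that some of the following constants are close to $1$.

\begin{lem}\label{lem:kernel}
Let $0\le\kappa\le\kappa_0$, $s>0$ and $m\ge N$. The following operators are bounded on $X_\kappa$, with norms
\begin{gather*}
\|e^{s\partial^2}\|\le1.01\,e^{N^2s/100},\qquad \|\partial e^{s\partial^2}\|\le Cs^{-1/2}e^{N^2s/100},\\
m^2\|Q_m\|\le1.01,\qquad m\|\partial Q_m\|\le1.01,\qquad \|\partial^2Q_m\|\le3 .
\end{gather*}
\end{lem}

\begin{proof}
For $\zeta\in R_\kappa$ let $\Gamma_\zeta$ be the polygonal line from $-\infty$ to $+\infty$ with vertices $-a,\zeta,a$. For real $\zeta$ let $\Gamma_\zeta=\R$. This line lies in $\R\cup R_\kappa$ and is a graph with slope at most $\kappa$. For $\zeta'\in\Gamma_\zeta$ and $y:=\re(\zeta-\zeta')$ we have
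$$
|\im(\zeta-\zeta')|\le\kappa|y|,\qquad|\de\zeta'|\le\sqrt{1+\kappa^2}\,|\de y|,\qquad w(\zeta')\le w(\zeta)e^{|y|/\eta}.
$$

The function $e^{s\partial^2}F$ is entire. By Cauchy's theorem its value at $\zeta$ can be computed by integrating along $\Gamma_\zeta$. Hence
$$
\frac{|e^{s\partial^2}F(\zeta)|}{w(\zeta)}\le|F|_\kappa\sqrt{1+\kappa^2}\int_\R\frac{e^{-(1-\kappa^2)y^2/4s}}{\sqrt{4\pi s}}\,e^{|y|/\eta}\,\de y .
$$
We use the elementary inequality $e^{|y|}\le e^{1/200}\cosh(201y)$. It bounds the right-hand side by
$$
|F|_\kappa\,e^{1/200}\sqrt{\frac{1+\kappa^2}{1-\kappa^2}}\,\exp\Big(\frac{201^2s}{(1-\kappa^2)\eta^2}\Big)\le1.01\,e^{N^2s/100}|F|_\kappa .
$$
On $\Gamma_\zeta$ the derivative of the heat kernel is at most $Cs^{-1}e^{-y^2/8s}$, which gives the second bound.

Next, integrating along $\Gamma_\zeta$, set
$$
J^+F(\zeta):=\int_{-\infty}^\zeta e^{-m(\zeta-\zeta')}F(\zeta')\,\de\zeta',\qquad
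J^-F(\zeta):=\int_\zeta^{\infty}e^{-m(\zeta'-\zeta)}F(\zeta')\,\de\zeta'.
$$
These functions are holomorphic in $R_\kappa$, and $\|J^\pm\|\le\sqrt{1+\kappa^2}/(m-\eta^{-1})\le1.01/m$. The remaining bounds follow from
$$
Q_m=\frac{J^++J^-}{2m},\qquad\partial Q_m=\frac{J^--J^+}{2},\qquad\partial^2Q_m=m^2Q_m-1. \qedhere
$$
\end{proof}

\section{Waves with large amplitude}
In this section we solve \eqref{model} with a wave whose final amplitude does not depend on $N$. We start with the linear problem, then choose the initial datum, and finally sum the nonlinear corrections.

\subsection{The linearized problem}
\begin{lem}\label{lem:scalar}
Let $0\le\kappa\le\kappa_0$.
\begin{enumerate}[$i)$]
\item Let $\lambda\ge5/4$ and $m\ge0$, and let $\mathcal A$ be $\partial D$ or $D\partial$. For $S\in X_{\kappa,\lambda}$, the bounded solution $F=\cH S$ of
$$
\partial_tF-\nu(\mathcal A-m^2)F=S,\qquad F(0)=0,
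$$
belongs to $X_{\kappa,\lambda}$ together with $\partial F$, and
$$
\lambda\|F\|_{\kappa,\lambda}\le1.03\,\|S\|_{\kappa,\lambda},\qquad\|\partial F\|_{\kappa,\lambda}\le CN\|S\|_{\kappa,\lambda}.
$$
\item Let $m\ge N$. There is a linear map $(F,G)\mapsto Z=\mathcal Z_m(F,G)$ from $X_\kappa^2$ to $X_\kappa$ such that $(1-m^{-2}\partial D)Z=F+m^{-1}\partial G$ and
$$
|Z|_\kappa\le1.02\,(|F|_\kappa+|G|_\kappa),\qquad|DZ|_\kappa\le Cm\,(|F|_\kappa+|G|_\kappa).
$$
\end{enumerate}
\end{lem}

\begin{proof}
$i)$ We have $\mathcal A=\partial^2+b\partial+b_1$, with $b_1=b'$ or $b_1=0$. Put
$$
\cH^0S(t):=\int_0^te^{-\nu m^2(t-s)}e^{\nu(t-s)\partial^2}S(s)\,\de s .
$$
By Lemma \ref{lem:kernel}, on $X_{\kappa,\lambda}$ we have $\|\cH^0\|\le1.01/(\lambda-0.01)\le1.02/\lambda$ and $\|\partial\cH^0\|\le C\nu^{-1/2}\le CN$. Therefore $\nu(b\partial+b_1)\cH^0$ has norm at most $C/N$, and
$$
\cH=\cH^0\big(1-\nu(b\partial+b_1)\cH^0\big)^{-1}
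$$
satisfies the stated bounds. Bounded solutions of this parabolic problem are unique.

$ii)$ We solve $Z=m^2Q_mF+\partial Q_m(mG+bZ)$ by a Neumann series, which converges because $\|\partial Q_m\,b\|\le C/m$. This gives the equation and the first bound. The second follows from $\partial Z=m^2\partial Q_mF+\partial^2Q_m(mG+bZ)$.
\end{proof}

Consider now the linear system
\begin{equation}\label{linear}
\G v+\cC v+\nabla p=S,\qquad Df+\partial_zh=0,
\end{equation}
where $S=(S^f,S^g,S^h)$ is a wave. Derivatives of second order, time derivatives and $\nabla p$ are understood as distributions.

\begin{prop}\label{prop:linear}
Let $0\le\kappa\le\kappa_0$ and $\lambda\ge5/4$, and let $S$ be a wave of finite degree with coefficients in $X_{\kappa,\lambda}$. Then \eqref{linear} has a solution $(v,p)$ with $v(0)=0$ and $f_0=0$. The wave $v$ contains only the modes $n$ that occur in $S$, it does not depend on $\kappa$ or $\lambda$, and
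$$
\lambda\|v\|_{\kappa,\lambda}+N^{-1}\|\partial v\|_{\kappa,\lambda}+\|\G v\|_{\kappa,\lambda}+\|p^*\|_{\kappa,\lambda}+\|\partial p_0\|_{\kappa,\lambda}\le C\|S\|_{\kappa,\lambda}.
$$
\end{prop}

\begin{proof}
The modes decouple. For $n=0$ we take $f_0=0$, $g_0=\cH S_0^g$ and $\partial p_0=2\xi\Omega_{\nu t}g_0+S^f_0$.

Let $n\ge1$ and $m=nN$, and drop the index $n$. Given $f$, define
\begin{equation}\label{elim}
Z:=\partial_tf-\nu(\partial D-m^2)f,\qquad h:=-m^{-1}Df,\qquad p:=-m^{-2}DZ-m^{-1}S^h .
\end{equation}
The divergence condition then holds. Applying $D$ to the definition of $Z$ gives
\begin{equation}\label{heq}
\partial_th-\nu(D\partial-m^2)h=-m^{-1}DZ=S^h+mp,
\end{equation}
which is the third equation of \eqref{linear}. The first two equations become
\begin{equation}\label{reduced}
\begin{aligned}
(1-m^{-2}\partial D)Z&=2\xi\Omega_{\nu t}g+S^f+m^{-1}\partial S^h,\\
\partial_tg-\nu(\partial D-m^2)g&=S^g-\xi W_{\nu t}f .
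\end{aligned}
\end{equation}
So it suffices to solve
$$
Z=\mathcal Z_m(2\xi\Omega_{\nu t}g+S^f,S^h),\qquad f=\cH Z,\qquad g=\cH(S^g-\xi W_{\nu t}f).
$$
This is an affine fixed point problem for $g\in X_{\kappa,\lambda}$. By \eqref{coef} and Lemma \ref{lem:scalar}, its linear part has norm at most
$$
1.01\cdot1.02\cdot(1.03/\lambda)^2<3/4 .
$$
Hence it has a unique solution, and $\|g\|\le C\|S\|$, where we omit the indices of the norm. It follows that $\|Z\|+m^{-1}\|DZ\|\le C\|S\|$, and then $\|f\|+\|p\|\le C\|S\|$. Thus the three components of $\G v$ are bounded by $C\|S\|$. The bounds on $v$ and $\partial v$ now follow from Lemma \ref{lem:scalar}$\,i)$, applied to $f$, to $g$, and to the bounded solution $h$ of \eqref{heq}.
\end{proof}

\subsection{Construction of the initial data}
The envelope of the wave is
$$
\phi(x):=\exp\Big(-\frac1{a-x}-\frac1{a+x}\Big)\quad\text{for }|x|<a,\qquad\phi(x):=0\quad\text{for }|x|\ge a .
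$$
On $R_{\kappa_0}$ we have $\re\frac{1}{a\pm\zeta}\ge\frac1{2(a\pm\re\zeta)}$, so that $|\phi|\le e^{-1/(2d)}$. Let $\mathcal F$ be the space of functions $\phi\,\psi/(a^2-\zeta^2)^j$, extended by zero to $\R$, where $j\ge0$ and $\psi$ is holomorphic near the disc $|\zeta|\le3a$ and real on the real axis. This space is invariant under $\partial$ and under multiplication by such functions $\psi$. Each of its elements is smooth on $\R$ and is bounded by a multiple of $d$ on $R_{\kappa_0}$. By \eqref{weight}, its norm in $X_{\kappa_0}$ is bounded independently of $N$.

\begin{lem}\label{lem:seed}
There is a solution $(v^{(1)},p^{(1)})$ of \eqref{linear} with $S=0$, containing only the mode $n=1$, with the following properties.
\begin{enumerate}[$i)$]
\item For a constant $A$ that does not depend on $K$ or $N$,
$$
\|v^{(1)}\|_{\kappa_0,\gamma}+N^{-1}\|\partial v^{(1)}\|_{\kappa_0,\gamma}+\|\G v^{(1)}\|_{\kappa_0,\gamma}+\|p^{(1)}\|_{\kappa_0,\gamma}\le A .
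$$
\item The first component satisfies $\|f^{(1)}-e^{(\sigma-\mu)(t-T)}\phi\cos Nz\|_{0,\gamma}\le N^{-1/2}$.
\item The datum $v^{(1)}(0)$ is smooth and supported in $\{|x|\le a\}$. In each space $C^q$ it depends continuously on $\mu$, and
$$
\|v^{(1)}(0)\|_{C^q}\le C_{K,q}\,N^{q+\frac12-\frac34K}.
$$
\end{enumerate}
\end{lem}

\begin{proof}
Write $\e=1/N$. Take mode-one coefficients $f,g$ supported in $\{|x|\le a\}$, and define $Z,h,p$ by \eqref{elim} with $m=N$ and $S^h=0$. By \eqref{reduced}, the resulting wave solves \eqref{linear} with
\begin{align*}
S^f&=(1-\e^2\partial D)(\partial_t+\mu-\mu\e^2\partial D)f-2\Omega_{\mu\e^2t}\,g,\\
S^g&=(\partial_t+\mu-\mu\e^2\partial D)g+W_{\mu\e^2t}\,f .
\end{align*}
At $\e=0$ this operator is $\partial_t+\mu-M$, where
$$
M:=\begin{pmatrix}0&2\Omega\\-W&0\end{pmatrix}.
$$
The matrix $M$ has eigenvalues $\pm\sigma$ and holomorphic eigenvectors $(1,\pm\sigma/2\Omega)$. We look for
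\begin{equation}\label{wkb}
(f,g)=e^{(\sigma-\mu)(t-T)}\sum_{j=0}^{K}\e^{2j}\Pi_j,\qquad\Pi_0:=\phi\,(1,\sigma/2\Omega),
\end{equation}
where each $\Pi_j$ is a polynomial in $t,T,\mu$ with coefficients in $\mathcal F^2$.

Expand $\Omega_{\mu\e^2t}$ and $W_{\mu\e^2t}$ up to order $\e^{2K}$. The terms of order $\e^0$ in $(S^f,S^g)$ cancel. Those of order $\e^{2j}$ cancel if $(\partial_t+\sigma-M)\Pi_j$ equals a certain polynomial of the same kind, determined by $\Pi_0,\dots,\Pi_{j-1}$. In the basis of eigenvectors this operator is $\operatorname{diag}(\partial_t,\partial_t+2\sigma)$. Both entries map such polynomials onto such polynomials, because $\sigma$ has no zeros. So we can choose $\Pi_1,\dots,\Pi_K$ successively.

Call the resulting wave $\bar v$, with pressure $\bar p$ and source $\bar S$. By \eqref{param} and \eqref{coef} we have $\re\sigma-\mu\ge\gamma$. Therefore
$$
\|\bar S\|_{\kappa_0,\gamma}\le C_KT^{C_K}N^{-2K-2},\qquad
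\|\bar S\|_{\kappa_0,5/4}\le e^{T/2}\|\bar S\|_{\kappa_0,\gamma}\le N^{-1}.
$$
Let $(v',p')$ be the solution given by Proposition \ref{prop:linear} with source $-\bar S$ and $\lambda=5/4$. Set $v^{(1)}:=\bar v+v'$ and $p^{(1)}:=\bar p+p'$.

Since $\|\cdot\|_{\kappa_0,\gamma}\le\|\cdot\|_{\kappa_0,5/4}$, the contribution of $(v',p')$ to $i)$ and $ii)$ is at most $C/N$. In the contribution of $(\bar v,\bar p)$ to $i)$, every term that contains a positive power of $\e$ is at most $C_KT^{C_K}/N$. The other terms involve only $\Pi_0$ and $\sigma\Pi_0$, and are at most $C$. This proves $i)$ and $ii)$. Finally $v^{(1)}(0)=\bar v(0)$, so $iii)$ follows from \eqref{wkb}, because $e^{-\gamma T}=N^{-3K/4}$ and powers of $T$ are $o(N^{1/2})$.
\end{proof}

\subsection{The nonlinear problem}
The next proposition is the core of the paper. Its constants do not depend on $N$ or $K$.

\begin{prop}\label{prop:nonlinear}
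There is $\alpha_0>0$ such that, for $0<\alpha\le\alpha_0$, the system \eqref{model} has a wave solution $(v,p)$ with $f_0=0$ and $v(0)=\alpha v^{(1)}(0)$, which satisfies
\begin{gather}
\|v\|+N^{-1}\|\partial v\|+N^{-1}\|\partial_zv\|+\|\G v\|+\|\cN(v,v)\|+\|p^*\|+\|\partial p_0\|\le C\alpha,\label{size}\\
\|\partial_z(v-\alpha v^{(1)})\|\le C\alpha^2N,\label{second}
\end{gather}
where $\|\cdot\|=\|\cdot\|_{0,\gamma}$.
\end{prop}

\begin{proof}
For $k\ge2$ let $(v^{(k)},p^{(k)})$ be the solution given by Proposition \ref{prop:linear} with source
$$
S^{(k)}:=-\sum_{i+j=k}\cN(v^{(i)},v^{(j)})
$$
and $\lambda=k\gamma\ge3/2$. The wave $v^{(k)}$ has degree $k$. For $0\le\kappa<\kappa_0$ write $\tau:=1-\kappa/\kappa_0$, and let $M_k:=AB^{k-1}k^{-3}$, with $B\geq1$ to be chosen. We prove by induction on $k$ that, for all such $\kappa$,
\begin{equation}\label{induction}
\|v^{(k)}\|_{\kappa,k\gamma}\le M_k\tau^{1-k},\qquad\|\partial v^{(k)}\|_{\kappa,k\gamma}\le NkM_k\tau^{1-k}.
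\end{equation}
The case $k=1$ is Lemma \ref{lem:seed}$\,i)$.

Suppose that \eqref{induction} holds for an index $j$. We first remove the factor $N$ from the derivative, at the price of the weight $\ell=d+\eta$. For the part $d$ we use \eqref{cauchy}, with $\kappa'$ defined by $1-\kappa'/\kappa_0=\tau j/(j+1)$. Then $\kappa'-\kappa=\kappa_0\tau/(j+1)$, and $(1+1/j)^{j-1}\le e$. For the part $\eta=\Lambda/N$ we use the second bound in \eqref{induction}. The result is
\begin{equation}\label{slow}
\|\ell\,\partial v^{(j)}\|_{\kappa,j\gamma}\le CjM_j\tau^{-j}.
\end{equation}
The divergence condition gives $h_n^{(j)}=-Df_n^{(j)}/(nN)$, and $v^{(j)}$ has degree $j$. Hence
\begin{equation}\label{fast}
\|\ell\,h^{(j)}\|_{\kappa,j\gamma}\le CN^{-1}jM_j\tau^{-j},\qquad
\|\partial_zv^{(j)}\|_{\kappa,j\gamma}\le NjM_j\tau^{1-j}.
\end{equation}

Now assume \eqref{induction} for all indices below $k$, and let $i+j=k$. We apply \eqref{product} to each term of $\cN(v^{(i)},v^{(j)})$. For $f^{(i)}\partial v^{(j)}$ we use \eqref{induction} and \eqref{slow}. For $h^{(i)}\partial_zv^{(j)}$ we use \eqref{fast}, and the two powers of $N$ cancel. The terms containing $b$ need only \eqref{induction}. We obtain
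\begin{equation}\label{source}
\|S^{(k)}\|_{\kappa,k\gamma}\le C\tau^{1-k}\sum_{i+j=k}ij\,M_iM_j
\le CA^2B^{k-2}k^{-2}\tau^{1-k},
\end{equation}
because $\sum_{i+j=k}i^{-2}j^{-2}\le Ck^{-2}$. By Proposition \ref{prop:linear},
$$
k\|v^{(k)}\|_{\kappa,k\gamma}+N^{-1}\|\partial v^{(k)}\|_{\kappa,k\gamma}\le\frac{CA}{B}\,kM_k\tau^{1-k}.
$$
Choosing $B\ge CA$ closes the induction.

Let $\alpha_0:=1/(2B)$, and set $v:=\sum_k\alpha^kv^{(k)}$ and $p:=\sum_k\alpha^kp^{(k)}$. We use \eqref{induction}, \eqref{fast}, \eqref{source} and Proposition \ref{prop:linear} with $\kappa=0$, together with $\|\cdot\|_{0,\gamma}\le\|\cdot\|_{0,k\gamma}$. They show that all the series in \eqref{size} converge geometrically, and that $\sum_{k\ge2}\alpha^kS^{(k)}=-\cN(v,v)$. This proves \eqref{model}, \eqref{size} and \eqref{second}.
\end{proof}

\section{Enstrophy growth and dissipation}
\subsection{The solution on the torus}
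We identify a triple $(f,g,h)$ supported in $\{|x|<2a\}$ with the field $fe_r+ge_\vartheta+he_z$ on $\T^3$. Both theorems are consequences of the following statement.

\begin{prop}\label{prop:main}
There are $\alpha,c>0$, independent of $K$, such that the following holds for the parameters \eqref{param} and all large $N$. The solution of \eqref{NS} with datum
$$
u_0:=U+\alpha v^{(1)}(0)
$$
is smooth on $[0,T]$, and $\nu\|\nabla u(t)\|_{L^2}^2\ge c$ for all $t\in[T-1,T]$.
\end{prop}

\begin{proof}
Let $(v,p)$ be given by Proposition \ref{prop:nonlinear}.

\medskip
\noindent\underline{\em Step 1}\quad Localization.

\medskip
Let $\chi_0(r)$ be smooth, equal to $1$ on a closed disc whose interior contains the support of $V$, and equal to $0$ near $r=\pi$ and beyond. Put $U^\nu:=\chi_0V_{\nu t}e_\vartheta$. Then $(U^\nu\cdot\nabla)U^\nu$ is a gradient on $\T^3$, and $\|U^\nu\|_{C^1}\le C$. The error $\cR_0:=(\partial_t-\nu\Delta)U^\nu$ is supported where $\nabla\chi_0\neq0$. The Gaussian decay of the heat kernel gives
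$$
\|\cR_0\|_{L^\infty}\le Ce^{-c/(\nu T)}\le e^{-N}.
$$
By \eqref{coef}, $V$ has no zeros for $|x|\le3a$, so $\chi_0=1$ there.

Next take $\chi\in C_c^\infty((-2a,2a))$ with $\chi=1$ on $[-\frac32a,\frac32a]$. Since $f_0=0$, the function $f$ has a primitive $\partial_z^{-1}f$ with zero mean in $z$. Define
$$
\tilde v:=\chi v-(0,0,\chi'\partial_z^{-1}f),\qquad
\tilde p:=\chi p^*-\int_x^\infty\chi\,\partial p_0,\qquad u^a:=U^\nu+\tilde v .
$$
The field $u^a$ is divergence-free, has zero mean, and satisfies $u^a(0)=u_0$. The function $\tilde p$ is constant in space for $x\le-2a$ and vanishes for $x\ge2a$, so it is defined on $\T^3$. By \eqref{size},
\begin{equation}\label{lip}
\|u^a\|_{L^\infty}\le C,\qquad\|\nabla u^a(t)\|_{L^\infty}\le C+C\alpha Ne^{\gamma(t-T)} .
\end{equation}

\medskip
\noindent\underline{\em Step 2}\quad Size of the error.

\medskip
For a suitable pressure $P^a$ we have
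$$
\partial_tu^a+(u^a\cdot\nabla)u^a+\nabla P^a-\nu\Delta u^a=\cR:=\cR_0+\big[\G\tilde v+\cC\tilde v+\cN(\tilde v,\tilde v)+\nabla\tilde p\big].
$$
The bracket vanishes where $\chi=1$, by \eqref{model}, and it also vanishes outside the support of $\chi$. It remains to consider the region $\frac32a\le|x|\le2a$, where
$$
Nw\le\Lambda e^{-c_1N},\qquad c_1:=a/(2\Lambda).
$$
By \eqref{size}, the functions $v$, $\partial v$, $\partial_zv$, $\G v$, $\cN(v,v)$, $p^*$ and $\partial p_0$ are bounded by $CNw$. By \eqref{model}, so is $\nabla p$. Commuting $\G$ with $\chi$ or $\chi'$ produces only $v$ and $\partial v$. The operator $\partial_z^{-1}$ is bounded in our norms, and $D\partial-\partial D=-b'$. Thus each of the four terms in the bracket is bounded by $CNw$ in this region, and
\begin{equation}\label{error}
\|\cR\|_{L^\infty([0,T]\times\T^3)}\le Ce^{-c_1N}.
\end{equation}
The same bounds show that $(\partial_t-\nu\Delta)u^a$ is bounded on $[0,T]\times\T^3$. Since $u_0$ is smooth, it follows that $u^a\in L^2_tH^2\cap H^1_tL^2$.

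\medskip
\noindent\underline{\em Step 3}\quad Evolution under the Navier--Stokes flow.

\medskip
Let $u$ be the maximal smooth solution with datum $u_0$. It can be continued as long as its $H^1$ norm is bounded, see \cite{RRS}. On the part of $[0,T]$ where it exists, the difference $Y:=u-u^a$ has zero mean, vanishes at $t=0$, and satisfies
$$
\frac12\frac{\de}{\de t}\|Y\|_{L^2}^2+\nu\|\nabla Y\|_{L^2}^2\le\|\nabla u^a\|_{L^\infty}\|Y\|_{L^2}^2+\|\cR\|_{L^2}\|Y\|_{L^2}.
$$
By \eqref{lip},
$$
\int_0^T\|\nabla u^a\|_{L^\infty}\,\de t\le CK\log N+C_2\alpha N,
$$
where $C_2$ does not depend on $K$, $N$ or $\alpha$. We require $C_2\alpha\le c_1/2$. Then Gronwall's inequality and \eqref{error} give
\begin{equation}\label{L2}
\|Y(t)\|_{L^2}^2+\int_0^t\|\nabla Y\|_{L^2}^2\,\de s\le N^{C_K}e^{-c_1N}.
\end{equation}
Testing the equation for $Y$ with $-\Delta Y$, we get the usual estimate
$$
\frac{\de}{\de t}\|\nabla Y\|_{L^2}^2\le\frac{C}{\nu^3}\|\nabla Y\|_{L^2}^6+\frac C\nu\Big(\|u^a\|_{L^\infty}^2\|\nabla Y\|_{L^2}^2+\|\nabla u^a\|_{L^\infty}^2\|Y\|_{L^2}^2+\|\cR\|_{L^2}^2\Big).
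$$
As long as $\|\nabla Y\|_{L^2}\le1$, we integrate this in time and use \eqref{lip}, \eqref{error} and \eqref{L2}. This yields
\begin{equation}\label{H1}
\|\nabla Y(t)\|_{L^2}^2\le N^{C_K}e^{-c_1N}\le\tfrac14 .
\end{equation}
By continuity, \eqref{H1} holds as long as $u$ exists in $[0,T]$. Hence $u$ is smooth on all of $[0,T]$.

\medskip
\noindent\underline{\em Step 4}\quad Choice of the amplitude.

\medskip
Let $t\in[T-1,T]$. On the shell $\{|x|<a\}$ the radial component of $u^a$ is $f$, and $e^{(\sigma-\mu)(t-T)}\ge e^{-2}$. Lemma \ref{lem:seed}$\,ii)$ and \eqref{second} give
$$
\|\partial_zu^a(t)\|_{L^2}\ge N\big(c_2\alpha-C\alpha N^{-1/2}-C\alpha^2\big),
$$
where $c_2>0$ depends only on $\phi$ and $r_0$. We now fix $\alpha\le\min\{\alpha_0,c_1/(2C_2)\}$ with $C\alpha\le c_2/4$. For large $N$, \eqref{H1} then implies $\|\nabla u(t)\|_{L^2}\ge c_2\alpha N/2$. Since $\nu N^2\ge1/40$, the proposition follows with $c=c_2^2\alpha^2/160$.
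\end{proof}

\subsection{Proof of Theorem 1}
We begin with the second item. By \eqref{energy} and Poincar\'e's inequality,
$$
\int_0^\infty\E(u(t))\,\de t\le\tfrac14\|u_0\|_{L^2}^2\le\tfrac12E .
$$
Dividing by $E^{-1/2}$ gives the claim.

For the first item, choose $V\in C_c^\infty((0,\pi))$ with $V=2^{-1/2}r^{-2}$ near $r_0=1$. Then $\sigma_0=1$. By enlarging $V$ away from $r_0$ we may assume $\E(U)\ge1$. Given a large $E$, set
$$
\nu_0:=\big(\E(U)/E\big)^{1/2},\qquad N:=\lfloor(20\nu_0)^{-1/2}\rfloor,\qquad K:=5 .
$$
For $\nu\in[\nu_0,2\nu_0]$ the number $\mu=\nu N^2$ lies in $[\frac1{40},\frac1{10}]$. Let $u_0^\nu$ be the datum of Proposition \ref{prop:main}. By orthogonality in $z$ and Lemma \ref{lem:seed}$\,iii)$, the enstrophy $\E(u_0^\nu)$ is continuous in $\nu$ and satisfies
$$
\E(U)\le\E(u_0^\nu)\le2\E(U).
$$
So $\nu^{-2}\E(u_0^\nu)$ is at least $E$ at $\nu=\nu_0$ and at most $E/2$ at $\nu=2\nu_0$. We fix a value of $\nu$ for which it equals $E$.

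By \eqref{scaling}, the field $u(t):=\nu^{-1}u^\nu(t/\nu)$ solves \eqref{NS} with viscosity $1$, and $\E(u(0))=E$. It is smooth up to the time $5\nu\log N\le CE^{-1/2}\log E$. On the last subinterval of length $\nu\ge\nu_0\ge E^{-1/2}$, Proposition \ref{prop:main} gives
$$
\E(u(t))=\nu^{-2}\E(u^\nu(t/\nu))\ge\tfrac c2\,\nu^{-3}\ge\frac{c}{16\,\E(U)^{3/2}}\,E^{3/2}.
$$
This completes the proof.\qed

\subsection{Proof of Theorem 2}
Assume first that $\sigma_0=1$. Given $q$ and a small $\nu$, take $K:=5q$ and $N:=\lfloor(10\nu)^{-1/2}\rfloor$. Then $\mu=\nu N^2\in[\frac1{40},\frac1{10}]$. By Lemma \ref{lem:seed}$\,iii)$, the datum of Proposition \ref{prop:main} satisfies
$$
\|u_0^\nu-U\|_{C^q}\le C_qN^{q+\frac12-\frac{15}4q}\le C_qN^{-\frac94q}=o(\nu^q).
$$
The proposition gives the conclusion with $T_\nu=5q\log N$. The general case follows by applying this to $U/\sigma_0$ with viscosity $\nu/\sigma_0$, and then using \eqref{scaling} with $\beta=\sigma_0$.\qed

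\section{Stability for short times}
We conclude by checking that the dissipation in Theorem 2 cannot appear sooner. This is the classical relative energy estimate.

\begin{prop}\label{prop:time}
Let $U$ be a columnar vortex and $0<\nu\le1$. Let $u$ be a smooth solution of \eqref{NS} on $[0,t]$ with $\|u_0-U\|_{L^2}\le\nu^{1/2}$. Then
$$
\nu\int_0^t\|\nabla u\|_{L^2}^2\,\de s\le C\nu e^{Ct}.
$$
In particular, the times in Theorem 2 satisfy $T_\nu\ge c\log(1/\nu)$ for small $\nu$.
\end{prop}

\begin{proof}
Since $U$ is a steady Euler flow, $Y:=u-U$ satisfies
$$
\frac12\frac{\de}{\de t}\|Y\|_{L^2}^2+\nu\|\nabla Y\|_{L^2}^2\le\|\nabla U\|_{L^\infty}\|Y\|_{L^2}^2+\nu\|\Delta U\|_{L^2}\|Y\|_{L^2}.
$$
Gronwall's inequality gives $\nu\int_0^t\|\nabla Y\|_{L^2}^2\,\de s\le C\nu e^{Ct}$, and the contribution of $U$ is at most $C\nu t$. In Theorem 2 the dissipation up to time $T_\nu$ is at least $c/\sigma_0$, which forces $e^{CT_\nu}\ge c/\nu$.
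\end{proof}

\appendix
\section{}
The following standard fact was used in Section 2.1.

\begin{lem}\label{lem:heat}
Let $U=V(r)e_\vartheta$ be a columnar vortex, with $V$ real analytic near $r_0>0$. There is a complex disc centered at $r_0$ to which all the functions $\partial_s^jV_s$, $j\ge0$, extend holomorphically. For each $j$ they are bounded there uniformly in $s>0$.
\end{lem}

\begin{proof}
Let $U_2(y_1,y_2)$ be the second Cartesian component of $U$, let $F:=\Delta^jU_2$, and let $G_s$ be the one-dimensional heat kernel. Then
$$
\partial_s^jV_s(\zeta)=\int_\R G_s(y_2)\int_\R G_s(\zeta-y_1)F(y_1,y_2)\,\de y_1\,\de y_2,
$$
and the right-hand side is entire in $\zeta$. There is $\rho>0$, independent of $j$, such that $F$ extends holomorphically to a neighborhood of the closed polydisc with center $(r_0,0)$ and radius $\rho$. Let $|\zeta-r_0|\le\rho/4$.

For $|y_2|\le\rho$ we move the inner integral to the polygonal line with vertices $r_0-\rho$, $\zeta$, $r_0+\rho$. Its slope is at most $1/3$, so the inner integral is bounded uniformly in $s$, as in the proof of Lemma \ref{lem:kernel}. For $|y_2|>\rho$ the inner integral is at most $e^{(\im\zeta)^2/4s}\sup_{\R^2}|F|$. This growth is compensated by $\int_{|y_2|>\rho}G_s\le2e^{-\rho^2/4s}$.
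\end{proof}

The expansions of $\Omega_s$ and $W_s$ at $s=0$ follow, on a smaller disc, from Taylor's formula in $s$ and Cauchy's estimate in $r$.

\begin{thebibliography}{99}

\bibitem{AD} D. Albritton and N. De Nitti, \emph{Sharp bounds on enstrophy growth for viscous scalar conservation laws}, Nonlinearity 36 (2023).

\bibitem{AO} D. Albritton and W. O\.za\'nski, \emph{Linear and nonlinear instability of vortex columns}, arXiv preprint (2023).

\bibitem{AP11} D. Ayala and B. Protas, \emph{On maximum enstrophy growth in a hydrodynamic system}, Physica D 240 (2011).

\bibitem{AP17} D. Ayala and B. Protas, \emph{Extreme vortex states and the growth of enstrophy in three-dimensional incompressible flows}, J. Fluid Mech. 818 (2017).

\bibitem{Bay} B. J. Bayly, \emph{Three-dimensional centrifugal-type instabilities in inviscid two-dimensional flows}, Phys. Fluids 31 (1988).

\bibitem{BGK} Z. Bradshaw, Z. Gruji\'c and I. Kukavica, \emph{Local analyticity radii of solutions to the 3D Navier--Stokes equations with locally analytic forcing}, J. Differential Equations 259 (2015).

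\bibitem{BCCDS} E. Bru\`e, M. Colombo, G. Crippa, C. De Lellis and M. Sorella, \emph{Onsager critical solutions of the forced Navier--Stokes equations}, Commun. Pure Appl. Anal. 23 (2024).

\bibitem{BD} E. Bru\`e and C. De Lellis, \emph{Anomalous dissipation for the forced 3D Navier--Stokes equations}, Comm. Math. Phys. 400 (2023).

\bibitem{CP} A. Cheskidov and Q. Peng, \emph{Anomalous dissipation at Onsager-critical regularity}, arXiv:2512.24568.

\bibitem{CGM} C. Cheverry, O. Gu\`es and G. M\'etivier, \emph{Large-amplitude high-frequency waves for quasilinear hyperbolic systems}, Adv. Differential Equations 9 (2004).

\bibitem{CL} G. Ciampa and R. Luc\`a, \emph{Localization of Beltrami fields: global smooth solutions and vortex reconnection for the Navier--Stokes equations}, arXiv preprint (November 2023).

\bibitem{CC} A. D. D. Craik and W. O. Criminale, \emph{Evolution of wavelike disturbances in shear flows: a class of exact solutions of the Navier--Stokes equations}, Proc. Roy. Soc. London A 406 (1986).

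\bibitem{FV} S. Friedlander and M. M. Vishik, \emph{Instability criteria for the flow of an inviscid incompressible fluid}, Phys. Rev. Lett. 66 (1991).

\bibitem{Gr} E. Grenier, \emph{On the nonlinear instability of Euler and Prandtl equations}, Comm. Pure Appl. Math. 53 (2000).

\bibitem{GN} E. Grenier and T. T. Nguyen, \emph{$L^\infty$ instability of Prandtl layers}, Ann. PDE 5 (2019).

\bibitem{JY} I.-J. Jeong and T. Yoneda, \emph{Quasi-streamwise vortices and enhanced dissipation for the incompressible 3D Navier--Stokes equations}, arXiv:2012.14621.

\bibitem{KYP} D. Kang, D. Yun and B. Protas, \emph{Maximum amplification of enstrophy in three-dimensional Navier--Stokes flows}, J. Fluid Mech. 893 (2020); arXiv:1909.00041.

\bibitem{KVW} I. Kukavica, V. Vicol and F. Wang, \emph{The inviscid limit for the Navier--Stokes equations with data analytic only near the boundary}, Arch. Ration. Mech. Anal. 237 (2020).

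\bibitem{LH} A. Lifschitz and E. Hameiri, \emph{Local stability conditions in fluid dynamics}, Phys. Fluids A 3 (1991).

\bibitem{LD} L. Lu and C. R. Doering, \emph{Limits on enstrophy growth for solutions of the three-dimensional Navier--Stokes equations}, Indiana Univ. Math. J. 57 (2008).

\bibitem{OAI} OpenAI, \emph{Navier--Stokes finite-time singularity construction} (2026), \url{https://openai.com/index/navier-stokes-solution}.

\bibitem{Pr} B. Protas, \emph{Extreme flows: where physics meets mathematically rigorous bounds}, arXiv:2608.04859.

\bibitem{Ray} Lord Rayleigh, \emph{On the dynamics of revolving fluids}, Proc. Roy. Soc. London A 93 (1917).

\bibitem{RRS} J. C. Robinson, J. L. Rodrigo and W. Sadowski, \emph{The Three-Dimensional Navier--Stokes Equations: Classical Theory}, Cambridge University Press, 2016.

\bibitem{Wa} W. Walter, \emph{An elementary proof of the Cauchy--Kowalevsky theorem}, Amer. Math. Monthly 92 (1985).

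\bibitem{Bdry} \emph{Anomalous dissipation in a boundary-driven incompressible fluid}, arXiv:2612.20071.

\end{thebibliography}

\end{document}
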